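\documentclass[10pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}{Question}
\newtheorem{conj}{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Slice cables and the determinant of the companion}
\author{Claude}
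\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a nontrivial cable of a knot $K$ is smoothly slice, then the linking form of the double branched cover of $K$ is metabolic. This answers Miyazaki's question on slice cables for every knot whose determinant is not a square. For the same knots we prove a concordance version of the Gordon--Luecke theorem. Both results rest on a new property of instanton knot homology: mod 2, the rank of the map induced by any smooth concordance is at least the square-free part of the determinant.
\end{abstract}
\maketitle

\section{Introduction}

Let $K_{p,q}$ denote the $(p,q)$-cable of a knot $K\subset S^3$, where $p\ge 2$ is the winding number. If $K$ is slice, then so are $K_{p,1}$ and $K_{p,-1}$, while $K_{p,q}$ is never slice when $|q|>1$ (see \cite[Proposition 4.1]{Mei}). Miyazaki \cite[Question 3]{Miy} asked whether a nonslice knot can have a slice cable. The expected answer is the following, which is part of a conjecture of Kang and Park \cite[Conjecture 1]{KP}.

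\begin{conj}\label{conj:main}
If $K_{p,1}$ is slice, then $K$ is slice.
\end{conj}

The most elementary way to see that $K$ is not slice is to check that $\det K$ is not a square. For odd $p$ this obstruction passes to the cable, since $\det K_{p,1}=\det K$. For even $p$ we have $\det K_{p,1}=1$, and the obstruction is lost. Many others can be lost with it. If $K$ is strongly negative-amphichiral and $p$ is even, then $K_{p,1}$ is strongly rationally slice \cite{Kaw,KP}. In particular it is algebraically slice, and invariants such as $\tau$, $\varepsilon$ and $\Upsilon$ vanish on it.

Progress on Conjecture~\ref{conj:main} has therefore been made under additional hypotheses on $K$. Involutive knot Floer homology was applied to odd cables in \cite{HKPS,KP,HM}, and in \cite{KP} to $(2,1)$-cables of odd cables of certain torsion knots. The $(2,1)$-cable of the figure-eight knot was shown to be nonslice by Dai, Kang, Mallick, Park and Stoffregen \cite{DKMPS}; see also \cite{ACMPS}. Kang, Park and Taniguchi \cite{KPT} then treated all cables of the figure-eight knot. For fibered knots there are also results which concern ribbon disks or assume the slice-ribbon conjecture \cite{Miy,AR}. In this article we show that the determinant obstruction always survives cabling, with no hypothesis on $K$ or on $p$. Let $\Sigma(K)$ be the double branched cover of $K$.

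\begin{thm}\label{thm:cable}
Let $K$ be a knot in $S^3$ and let $p\ge2$. If $K_{p,1}$ or $K_{p,-1}$ bounds a smooth disk in a $\Z/2$-homology ball, then the linking form of $\Sigma(K)$ is metabolic. In particular, if $\det K$ is not a square, then no nontrivial cable of $K$ is smoothly slice.
\end{thm}

The theorem applies to every knot of Arf invariant one, since then $\det K\equiv\pm3 \pmod 8$. It applies equally to many knots of Arf invariant zero. For example, the amphichiral genus one two-bridge knots have determinant $4n^2+1$ and Arf invariant $n \bmod 2$, for $n\geq 1$. So all of their even cables are strongly rationally slice but not slice.

Our second result concerns knot exteriors. Gordon and Luecke \cite{GL} proved that a homeomorphism between the exteriors of two nontrivial knots preserves meridians. We prove the analogous statement for homology cobordisms which are products along the boundary torus.

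\begin{thm}\label{thm:GL}
Let $K$ and $J$ be knots in $S^3$, and suppose that the linking form of $\Sigma(K)$ is not metabolic. Then every smooth $\Z/2$-homology cobordism from the exterior of $K$ to the exterior of $J$ identifies their meridians.
\end{thm}

Thus a knot of nonsquare determinant is determined up to homology concordance by the homology cobordism class of its exterior. Some hypothesis is needed in Theorem~\ref{thm:GL}, because its conclusion fails for slice knots.

Both theorems come from a lower bound for concordance maps on the reduced singular instanton homology $I^\natural$ of Kronheimer and Mrowka \cite{KM}.

\begin{thm}\label{thm:rank}
For every smooth concordance from $K$ to $J$, the rank of the induced map
\[
I^\natural(S^3,K;\F_2)\longrightarrow I^\natural(S^3,J;\F_2)
\]
is at least the square-free part of $\det K$. In particular, the map is injective if $K$ is quasi-alternating and $\det K$ is square-free.
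\end{thm}

Injectivity results of this kind are known for ribbon concordances, beginning with \cite{Zem}, and for concordances starting at torus knots \cite{DS2,ISST}. Theorem~\ref{thm:rank} makes no assumption on the concordance, and it gives information when $K$ has finite order.

\subsection*{Organization and proof outline}
Section~\ref{sec:prelim} collects the facts about instanton homology that we use. In Section~\ref{sec:dihedral} we prove Theorem~\ref{thm:rank}. We double a concordance, glue $N$ copies of the double in a circle, and compute a degree zero Donaldson invariant of the resulting closed manifold. A cyclic symmetry reduces this invariant, modulo a large power of $2$, to a count of dihedral representations. The rank bound appears in the $2$-adic limit. This step draws on several earlier ideas: Kronheimer's count of metabelian representations on knot surgery manifolds \cite{Kro}, the orbit counting of Ruberman and Saveliev \cite{RS}, the Lefschetz numbers of self-concordances of Juh\'asz and Zemke \cite{JZ}, and the flip symmetry of singular instanton theory \cite{DS1}.

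In Section~\ref{sec:twisted} we isolate a property of the dual knots of $1/k$-surgeries on knots in $S^3$, for $k>0$, and show that it is preserved by connected sums. In Section~\ref{sec:cables} we show that a slice cable gives a slice connected sum of such dual knots. This forces a concordance map to have stable rank at most one, and Theorems~\ref{thm:cable} and~\ref{thm:GL} follow.

\subsection*{Questions}
Our method sees the Alexander module only at $t=-1$, so it does not settle Conjecture~\ref{conj:main} when the linking form is metabolic.

\begin{qn}
If $K_{p,1}$ is slice, must $K$ be algebraically slice?
\end{qn}

Kang and Park conjecture further that the cables of a nonslice knot have infinite order. We do not prove this.

\begin{qn}
If $\det K$ is not a square, does $K_{p,1}$ have infinite order in the concordance group?
\end{qn}

\subsection*{Notation and conventions}
Manifolds are smooth, compact and oriented. We write $\F=\F_2$, and Floer groups have coefficients in $\F$ unless we say otherwise. An open tubular neighborhood is denoted by $\nu$. For a class $a\in H^1(X;\F)$, the flat real line bundle with $w_1=a$ is denoted by $\ell_a$. A linking form is \emph{metabolic} if some subgroup equals its own annihilator.

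\section{Instanton homology of knot exteriors}\label{sec:prelim}

By a \emph{knot exterior} we mean the exterior $E$ of a knot in an integer homology sphere. Let $\lambda$ be the nullhomologous slope on $\partial E$. A \emph{meridian} of $E$ is any slope $\mu$ at distance one from $\lambda$. The Dehn filling $E(\mu)$ is a homology sphere, so a pair $(E,\mu)$ is the same thing as a knot in a homology sphere. We orient $\mu$ and $\lambda$ so that $a\mu+b\lambda$ is the surgery slope $a/b$ of this knot.

A \emph{$\Z/2$-homology cobordism} $W\colon E\to E'$ is a $4$-manifold with
\[
\partial W=-E\cup(\partial E\times[0,1])\cup E'
\]
such that the inclusions of $E$ and $E'$ induce isomorphisms on homology with $\F$ coefficients. It identifies $\partial E$ with $\partial E'$, and this identification preserves the slope $\lambda$. We write $\overline W\colon E'\to E$ for the reversed cobordism. A \emph{self-cobordism} of $E$ is a $\Z/2$-homology cobordism $E\to E$ which induces the identity on $\partial E$. An example is $\overline W\circ W$.

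For a slope $\gamma$, let $K_\gamma\subset E(\gamma)$ be the core of the filling torus. Using the framed and the reduced singular instanton homology of \cite{KM}, put
\[
V_\gamma(E)=I^\sharp(E(\gamma)),\qquad S_\gamma(E)=I^\natural(E(\gamma),K_\gamma).
\]
We place the basepoints in the filling torus. A cobordism $W$ then induces maps on these groups, functorially, by gluing in the product of the filling torus with an interval. Reversing the orientation of $E$ replaces each group by its dual.

A map between such groups is \emph{natural} if it commutes with the maps induced by self-cobordisms. All maps in (I1)--(I3) below come from cobordisms which contain $E\times[0,1]$ with a product bundle. They are therefore natural, by the composition law.

\smallskip
\noindent\textbf{(I1) Closures.}
Give $T^3$ the coordinates $(x,y,z)$. Call the tori $\{z=\mathrm{const}\}$ \emph{horizontal}, let $R=\{z=0\}$, and let $\omega$ be a circle in the $z$ direction. Let $c$ be an essential simple closed curve in a horizontal torus, disjoint from $R\cup\omega$. For slopes $\gamma,\delta$ at distance one, let $T^3[E;\gamma,\delta]$ be the result of replacing $\nu c$ by $E$, so that the surface framing of $c$ becomes $\gamma$ and the meridian of $c$ becomes $\delta$.

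For such a manifold $M$, let $\tilde I(M)$ be Floer's instanton homology for the $SO(3)$ bundle with $w_2$ dual to $\omega$. It is relatively $\Z/8$-graded, and the class dual to $R$ acts on it as an involution of degree $4$. Write $I(M)$ for the quotient, so that $\tilde I(M)$ consists of two copies of $I(M)$. Floer's excision theorem gives an isomorphism
\[
I(T^3[E;\gamma,\delta])\cong S_\gamma(E)
\]
which commutes with all cobordisms supported in $E$ \cite[Theorem 5.6 and \S5.4]{KM}; see also \cite[\S2]{Ye}. Similarly, if $E_1$ and $E_2$ are inserted along curves in two different horizontal tori, then excision identifies $I$ of the result with $S_{\gamma_1}(E_1)\otimes S_{\gamma_2}(E_2)$, compatibly with cobordisms supported in $E_1$ or $E_2$. These statements hold for arbitrary $3$-manifolds with torus boundary.

\smallskip
\noindent\textbf{(I2) Floer's exact triangle.}
Let $\mu$ be a meridian of $E$ and let $M=T^3[E;\lambda+n\mu,\mu]$. Attach a $2$-handle to $M$ along a copy of $\mu$, framed by $\partial E$. The result is $T^3\#E(\mu)$, so we obtain a map $b_n\colon S_{\lambda+n\mu}(E)\to V_\mu(E)$. Surgery on the same curve with framing $+1$ gives $T^3[E;\lambda+(n-1)\mu,\mu]$. Floer's exact triangle \cite[Theorem 2.1]{Sca} therefore reads
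\begin{equation}\label{eq:floer}
\cdots\longrightarrow V_\mu(E)\longrightarrow S_{\lambda+(n-1)\mu}(E)\longrightarrow S_{\lambda+n\mu}(E)\xrightarrow{\ b_n\ }V_\mu(E)\longrightarrow\cdots.
\end{equation}
In Floer's triangle the bundle on one of the three manifolds is changed by the core of the surgery torus. We make this change at $S_{\lambda+(n-1)\mu}(E)$, so that $b_n$ is defined using the product bundle data $\omega\times[0,1]$. The change does not affect the group, because the meridian of $c$ bounds a surface in $T^3\smallsetminus\nu c$.

Applied to closed fillings, the same theorem gives an exact triangle among $V_\mu(E)$, $V_{\mu+\lambda}(E)$ and the group $V'_\lambda(E)$, which is $I^\sharp(E(\lambda))$ taken with the bundle dual to $K_\lambda$.

\smallskip
\noindent\textbf{(I3) Bhat's exact triangle.}
For a framed knot $L\subset Y$, Bhat \cite[Theorem 1.1]{Bha} constructs an exact sequence of cobordism maps
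\[
I^\sharp(Y_{n+2}(L))\longrightarrow I^\sharp(Y,L)\longrightarrow I^\sharp(Y_n(L)).
\]
There is also a skein triangle relating $I^\sharp(Y,L)$ to two copies of $I^\natural(Y,L)$. Over $\F$ we have $\dim I^\sharp(Y,L)=2\dim I^\natural(Y,L)$ by \cite[Lemma 7.7]{KM2}; see \cite[\S2]{Ye} for both facts. So the skein triangle is a short exact sequence
\[
0\longrightarrow I^\natural(Y,L)\longrightarrow I^\sharp(Y,L)\longrightarrow I^\natural(Y,L)\longrightarrow0.
\]

\smallskip
\noindent\textbf{(I4) Dimension formulae.}
Let $E$ be the exterior of a knot in $S^3$, with its usual meridian $\mu$. There are integers $r_0$ and $m_0$ such that, for coprime $a,b$ with $b\ge1$,
\[
\dim S_{a\mu+b\lambda}(E)=br_0+|a-bm_0|.
\]
The same formula gives $\dim V_{a\mu+b\lambda}(E)$ whenever $a/b$ is not an even integer. The first statement is due to Ye \cite[Theorem 1.3]{Ye}. The second is due to Li and Ye \cite[Theorem 1.1]{LY}, and independently to Ghosh and Miller Eismeier \cite{GME}.

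\smallskip
The \emph{stable rank} of an endomorphism $f$ of a finite-dimensional vector space is the rank of $f^N$ for large $N$. By the Fitting decomposition, passing to the image of $f^N$ preserves exact sequences. Note also that $fg$ and $gf$ have the same stable rank.

\begin{lem}\label{lem:ineq}
Let $C$ be a self-cobordism of $E$, let $\mu$ be a meridian, and put $\mu_j=\mu+j\lambda$. Denote by $s_j$, $s_\lambda$ and $v_j$ the stable ranks of $C$ on $S_{\mu_j}(E)$, $S_\lambda(E)$ and $V_{\mu_j}(E)$. Then for every $j$,
\begin{enumerate}
\item $s_{j+1}\le s_\lambda+v_j$;
\item $2s_j\le v_{j-1}+v_{j+1}$;
\item $v_{j+1}\le 2v_j+v_{j-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), use \eqref{eq:floer} with the meridian $\mu_j$ and $n=1$. For (2), apply (I3) to the knot $(E,\mu_j)$, whose $\pm1$-surgeries are $E(\mu_{j\pm1})$. For (3), let $v'$ be the stable rank on $V'_\lambda(E)$. The last triangle in (I2) gives $v_{j+1}\le v_j+v'$ and $v'\le v_{j-1}+v_j$.
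\end{proof}

\section{Dihedral connections and the rank of a concordance}\label{sec:dihedral}

Throughout this section $W\colon E\to E'$ is a $\Z/2$-homology cobordism and $C=\overline W\circ W$. Let $x$ denote the nonzero class in $H^1(W;\F)$, as well as its restrictions and extensions. Let $\Omega$ be the group of elements of odd order in $U(1)$, regarded as a local system on which $x$ acts by inversion. For a space $Z$ equipped with the class $x$, put
\[
\cD(Z)=H^1(Z;\Omega).
\]
Let $\cL\subset\cD(E)\oplus\cD(E')$ be the image of $\cD(W)$. Let $\cL_E$ be its projection to $\cD(E)$, and set
\[
P=\{a\mid(a,0)\in\cL\},\qquad d(W)=|\cL_E/P|.
\]

\begin{lem}\label{lem:d}
If $E$ is the exterior of $K$, then $d(W)=\det K/|P|^2$. In particular $d(W)$ is odd. If $d(W)=1$, then the linking form of $\Sigma(K)$ is metabolic.
\end{lem}

\begin{proof}
Fill $W$ along the meridian of $K$ and take the double branched cover. This is a $\Z/2$-homology cobordism $\Sigma_W$ from $\Sigma(K)$ to a manifold $\Sigma'$. By transfer, $\cD(E)$, $\cD(E')$ and $\cD(W)$ are the anti-invariant parts of $H^1(\,\cdot\,;\Q/\Z)$ of $\Sigma(K)$, $\Sigma'$ and $\Sigma_W$. The invariant parts vanish for the two $3$-manifolds. So $\cL$ is the whole image of $H^1(\Sigma_W;\Q/\Z)$ in the cohomology of the boundary. By duality, it is its own annihilator under the linking form. It follows that $\cL_E=P^\perp$, which proves the lemma.
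\end{proof}

The goal of this section is the following refinement of Theorem~\ref{thm:rank}.

\begin{thm}\label{thm:stable}
For every meridian $\mu$ of $E$, the stable rank of $C$ on $S_\mu(E)$ is at least $d(W)$.
\end{thm}

Let $M=T^3[E;\mu,\lambda]$, where $c$ is a circle in the $x$ direction. Gluing $(T^3\smallsetminus\nu c)\times[0,1]$ to $C$ gives a cobordism from $M$ to itself. Let $\Phi$ be the induced map on $\tilde I(M;\Z)$. Gluing $N$ copies of this cobordism in a circle gives a closed $4$-manifold
\[
X_N=X^\circ\cup Z_N,\qquad X^\circ=(T^3\smallsetminus\nu c)\times S^1,
\]
where $Z_N$ is the union of the copies of $C$. Let $t$ be the coordinate on the new circle. The four coordinates define mod 2 cohomology classes on $X^\circ$. These extend over $X_N$, and we call them $x,y,z,t$. Write $U(1)^-$ for the local system $U(1)$ twisted by $x$.

\begin{lem}\label{lem:homology}
The manifold $X=X_N$ has the following properties.
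\begin{enumerate}
\item Its Euler characteristic and signature vanish.
\item The classes $x,y,z,t$ form a basis of $H^1(X;\F)$, and they lift to integral classes.
\item $H^*(X;\ell_x)=0$, and $H^1(X;U(1)^-)=\big(H^1(X;\F)/\langle x\rangle\big)\oplus\cD(X)$.
\item $|\cD(X)|=d(W)\,\kappa^N$ for an odd integer $\kappa$ independent of $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from additivity.

The inclusion $\mu\times S^1\subset Z_N$ is an isomorphism on $\F$-homology. Hence it is an isomorphism on homology with coefficients in the localization $\Z_{(2)}$, and in its twist $\Z_{(2)}^-$ by $x$. Part (2) now follows from the Mayer--Vietoris sequence.

Each of $X^\circ$, $\partial Z_N$ and $\mu\times S^1$ has a circle factor on which $x$ is nontrivial. So their homology with coefficients in $\Z_{(2)}^-$ is killed by $2$. By Mayer--Vietoris, $H^*(X;\ell_x)=0$, and $H_1(X;\Z_{(2)}^-)$ is a quotient of $H_1(X^\circ;\Z_{(2)}^-)$. Thus $H^1(X;U(1)^-)$ is finite and its $2$-primary part is killed by $2$. The coefficient sequence of the squaring map on $U(1)^-$ identifies this part with $H^1(X;\F)/\langle x\rangle$. This proves (3).

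For (4), note that $X^\circ$ and $\partial Z_N$ are acyclic with coefficients in $\Omega$, and that $H^0(E;\Omega)=H^0(E';\Omega)=0$. So an element of $\cD(X)$ is a choice of elements of $\cD$ on the $2N$ copies of $W$ and $\overline W$ which agree on the common boundaries. Therefore $|\cD(X)|=\operatorname{tr}T^N$, where $T(a,a')$ is the number of elements of $\cD(C)$ restricting to $a$ and $a'$ on the two ends.

Let $k$ be the order of the kernel of $\cD(W)\to\cL$, and let $P'=\{b\mid(0,b)\in\cL\}$. Then $T(a,a')=k^2|P'|$ if $a,a'\in\cL_E$ and $a-a'\in P$, and $T(a,a')=0$ otherwise. So $T$ is $\kappa=k^2|P'||P|$ times a projection of rank $d(W)$.
\end{proof}

From now on $N$ is even, $q$ is the largest power of $2$ dividing $N$, and $X=X_N$. Consider the $SO(3)$ bundle
\[
\xi=\ell_x\oplus\big((\ell_y\oplus\ell_{x+y})\otimes\ell_t\big)
\]
with its flat connection $A_0$ and the gauge transformation $\iota=\operatorname{diag}(1,-1,-1)$. Squares of degree one classes vanish by Lemma~\ref{lem:homology}(2), so $w_2(\xi)=x(y+t)$. Also $p_1(\xi)=0$.

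Recall that an $SO(3)$ gauge transformation has a class in $H^1(X;\F)$, which vanishes exactly when it comes from the determinant-one gauge group. Every class occurs. The rotation by $\pi$ about a line subbundle $L$ has class $w_1(L)$. In particular, $\iota$ has class $x$.

Let $\cM$ be the moduli space of anti-self-dual connections on $\xi$ modulo determinant-one gauge transformations. Since $p_1(\xi)=0$, it consists of the flat connections and is compact. It has no reducible points, because $w_2(\xi)$ is nonzero on $R$. Its expected dimension is zero. Let $\#\cM$ be the degree zero Donaldson invariant, that is, the signed count of points after a small perturbation.

The bundle $\xi$ is obtained from the bundle defining $\Phi^N$ by identifying the two ends by $\iota$. The gluing theorem for admissible bundles \cite{BD,Don2} gives
\begin{equation}\label{eq:trace}
\#\cM=\pm2\str\big(\iota_*\Phi^N\big),
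\end{equation}
where $\str$ is the $\Z/2$-graded trace on $\tilde I(M;\Q)$. The factor $2$ appears because $M$ is nonseparating, so that the two gluing parameters $\pm1$ give distinct points. For instance, if $E$ is a solid torus and $W$ is a product, then $X=T^4$ and both sides have absolute value $4$. The map $\iota_*$ satisfies $\iota_*^2=\pm1$. It commutes with $\Phi$ up to sign, since $\iota$ extends over the cobordism.

We compute $\#\cM$ modulo $q$ using a symmetry. The bundles $\ell_x$ and $\ell_y$ are pulled back under the cyclic cover $X\to X_{N/q}$. The bundle $\ell_t$ is pulled back from the M\"obius bundle over $S^1$. Rotation of $S^1$ by $1/q$ of a turn lifts to the M\"obius bundle by parallel transport, and the $q$-th power of the lift is $-1$. So the generating deck transformation lifts to an automorphism $g$ of $(\xi,A_0)$ with $g^q=\iota$. Choose an invariant metric on $X$. Then
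\[
G=\langle g\rangle\cong\Z/2q
\]
acts on the configuration space and preserves the anti-self-duality equation. Since $\iota$ is the only involution in the $2$-group $G$, the action is free away from the fixed set of $\iota$.

We will repeatedly use the following observation. A flat connection $A$ on $\xi$ restricts on $R$ to the connection whose holonomy is the Klein four-group. The automorphism group of this restriction is also the Klein four-group, and it injects into $H^1(R;\F)$. Hence $|\Aut(A)|\le4$, every automorphism of $A$ has order at most two, and \emph{an automorphism of $A$ is determined by its class}. The same holds on any connected submanifold containing $R$.

\begin{lem}\label{lem:fixed}
The fixed set $\cM^\iota$ has exactly $4|\cD(X)|$ points. If $[A]\in\cM^\iota$, then $(\xi,A)\cong\ell_x\oplus U$, where $U$ is a flat $O(2)$ bundle with $w_1(U)=x$ whose class in $H^1(X;U(1)^-)$ lies in $(y+t)+\cD(X)$.
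\end{lem}

\begin{proof}
The point $[A]$ is fixed exactly when $A$ has an automorphism $u$ of class $x$. Such a $u$ is unique. It is a rotation by $\pi$, so it splits $(\xi,A)$ as $\ell_x\oplus U$.

Flat $O(2)$ bundles with $w_1=x$ are classified by elements of $H^1(X;U(1)^-)$ up to sign. Write the class of $U$ as $a+\rho$, with $a\in H^1(X;\F)/\langle x\rangle$ and $\rho\in\cD(X)$. The class $w_2(U)$ is the mod 2 reduction of the twisted Euler class, which is the Bockstein of $a+\rho$. So it does not depend on $\rho$, and $w_2(\ell_x\oplus U)=xa$. Evaluating on tori in $X^\circ$ shows that $xa=x(y+t)$ if and only if $a=y+t$ modulo $x$. Conversely, for $a=y+t$ and any $\rho$, the bundle $\ell_x\oplus U$ has the same $w_2$ and $p_1$ as $\xi$. It is therefore isomorphic to $\xi$ \cite{DW}.

Each isomorphism class of flat connections gives $16/|\Aut(A)|$ points of $\cM$. The group $\Aut(A)$ has order $4$ exactly when the holonomy is diagonal, that is, when $\rho=0$. Otherwise it has order $2$. The total is $4+8\cdot\frac12(|\cD(X)|-1)=4|\cD(X)|$.
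\end{proof}

To compare the signs of these points we need a variant of Donaldson's orientability theorem \cite{Don1}. For an orthogonal connection $B$ on a real vector bundle, let $D_B=d_B^*\oplus d_B^+$.

\begin{lem}\label{lem:orient}
For every Euclidean vector bundle over $X$, every orthogonal gauge transformation preserves the orientations of the line bundle $\det D_B$ over the space of connections.
\end{lem}

\begin{proof}
The sign by which a gauge transformation $h$ acts is multiplicative and depends only on the homotopy class of $h$. It is unchanged when we add a bundle on which $h$ is the identity. So we may assume that $h$ is a map $X\to O(n)$ with $n$ large.

A constant reflection acts by $(-1)^{\operatorname{ind}(d^*\oplus d^+)}$, which is $1$ by Lemma~\ref{lem:homology}(1). A map to a unitary subgroup preserves the complex orientation. It is enough to see that such maps generate $[X,O(n)]$. After multiplying by a reflection, $h$ takes values in $SO(n)$. By Lemma~\ref{lem:homology}(2), after multiplying by a map to $U(1)$, it lifts to $\mathrm{Spin}(n)$. Since $SU(2)\to\mathrm{Spin}(n)$ is $4$-connected, it is then homotopic to a map to $SU(2)$.
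\end{proof}

Let $[A]\in\cM^\iota$, and let $G_A\subset G$ be its stabilizer. Each element of $G_A$ can be corrected by a determinant-one gauge transformation, unique up to sign, so that it fixes $A$. This gives an action of $G_A$ on $(\xi,A)=\ell_x\oplus U$ in which $\iota$ acts as $1\oplus(-1)$. The operator $D_A$ splits as $D_{\ell_x}\oplus D_U$, and $D_{\ell_x}$ is invertible by Lemma~\ref{lem:homology}(3).

Suppose that $|G_A|\ge4$. Then $j=g^{q/2}$ lies in $G_A$, and it acts on $(\xi,A)$ by a map $J$ with $J^2=1\oplus(-1)$. So $J$ is a complex structure on $U$-valued forms, and $D_U$ is complex linear. This gives an orientation $o(A)$ of $\det D_A$.

\begin{lem}\label{lem:sign}
Along a path of connections on $\xi$ from $A_0$ to $A$, the orientation $o(A_0)$ is carried to $o(A)$.
\end{lem}

\begin{proof}
The element $j$ covers the deck involution of $\pi\colon X\to X'=X_{N/2}$. The map $J\otimes j$ is an involution of $U\otimes\ell_t$. So $U=\pi^*U'\otimes\ell_t$ for a flat $O(2)$ bundle $U'$ on $X'$, with $J$ acting as $1\otimes j$. For $A_0$ this bundle is $U_0'=\ell_y\oplus\ell_{x+y}$.

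We claim that $U'$ and $U_0'$ are stably isomorphic. First restrict to the invariant $3$-torus $Q=R\times S^1\subset X^\circ$. By Lemma~\ref{lem:fixed}, there is a gauge transformation $h$ over $Q$ taking $A_0$ to $A$. Both $h^{-1}Jh$ and $j$ preserve $A_0|_Q$, so their ratio is an automorphism of $A_0|_Q$. Its class vanishes, because $Jj^{-1}$ has class zero and translations act trivially on $H^1(Q;\F)$. Hence $h^{-1}Jh=j$, and $U'$ and $U'_0$ are isomorphic as flat bundles over $\pi(Q)$.

The kernel of $\pi^*$ on $H^1(X';\F)$ is generated by the class $t$ of $X'$, which is nonzero modulo $x$ on $\pi(Q)$. Combining the pullback to $X$ with the restriction to $\pi(Q)$, we find that $w_1(U')=x$, and that the $2$-primary part of the class of $U'$ in $H^1(X';U(1)^-)$ is $y$. So $U'$ and $U'_0$ have the same $w_1$ and $w_2$. Both have $p_1=0$. These three classes determine a stable real bundle over a closed oriented $4$-manifold, which proves the claim.

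Choose a path of connections $B_\tau$ on $X'$ from $U_0'\oplus\R^m$ to $U'\oplus\R^m$. Then $\ell_x\oplus(\pi^*B_\tau\otimes\ell_t)$ is, up to gauge, a path from $A_0\oplus\ell_t^{\oplus m}$ to $A\oplus\ell_t^{\oplus m}$. Along this path the operator is invertible on the first summand, and complex linear for $1\otimes j$ on the second. So the path carries $o(A_0)\otimes o$ to $o(A)\otimes o$, where $o$ is the complex orientation for $\ell_t^{\oplus m}$. By Lemma~\ref{lem:orient}, the same is true of every path with these endpoints. Apply this to the sum of a path on $\xi$ and the constant path on $\ell_t^{\oplus m}$.
\end{proof}

\begin{prop}\label{prop:count}
We have $\#\cM\equiv\pm4\,d(W)\,\kappa^N\pmod q$.
\end{prop}

\begin{proof}
Let $[A]\in\cM^\iota$. The involution $\iota$ acts as $-1$ on $\ker D_A$ and on $\coker D_A$, and these spaces have the same dimension. Every element of $G_A$ other than $1$ and $\iota$ acts on $X$ without fixed points. By the equivariant index theorem \cite{AS}, it has the same trace on the two spaces. So there is a $G_A$-equivariant isomorphism $\Theta\colon\ker D_A\to\coker D_A$.

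In a small slice at $A$, add to the equation a small multiple of $\Theta\circ\mathrm{pr}$, multiplied by an invariant cutoff function. Here $\mathrm{pr}$ is the orthogonal projection to $\ker D_A$. Do this at one point of each orbit in $\cM^\iota$, and extend equivariantly. The added term vanishes on the fixed set of $\iota$. So the fixed solutions of the new equation are still the points of $\cM^\iota$, and they are now nondegenerate. The remaining solutions form a compact set on which $G$ acts freely. A further small equivariant perturbation, supported near this set, makes them nondegenerate too.

The group $G$ acts on the orientation of the determinant line through a character. So the signs along an orbit add up to zero or to plus or minus the size of the orbit. Free orbits, and orbits in $\cM^\iota$ with $|G_A|=2$, have size $2q$ and $q$ respectively. They contribute zero modulo $q$ both to $\#\cM$ and to $|\cM^\iota|$.

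If $|G_A|\ge4$, then the perturbed linearization at $A$ is the sum of $D_{\ell_x}$ and an invertible complex linear operator. So the sign of $[A]$ is obtained by comparing $o(A)$ with the global orientation. By Lemma~\ref{lem:sign}, all these points have the same sign. Hence $\#\cM\equiv\pm|\cM^\iota|\pmod q$. Now apply Lemma~\ref{lem:fixed} and Lemma~\ref{lem:homology}(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take $N=n!$ and let $n\to\infty$. Then $q\to\infty$, and $\kappa^N\to1$ in the ring $\widehat\Z_2$ of $2$-adic integers. On the finitely generated module $H=\tilde I(M;\Z)\otimes\widehat\Z_2$, the maps $\Phi^N$ converge to an idempotent $e$. It commutes with $\iota_*$, and $\Phi$ is invertible on $eH$. By \eqref{eq:trace} and Proposition~\ref{prop:count},
\[
\str(\iota_*e)=\pm2\,d(W).
\]
The eigenvalues of $\iota_*$ are fourth roots of unity. So $eH$ has rank at least $2d(W)$.

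By the universal coefficient theorem, $eH\otimes\F$ embeds in $\tilde I(M;\F)$, compatibly with $\Phi$. So the stable rank of $C$ on $\tilde I(M;\F)$ is at least $2d(W)$. By (I1), its stable rank on $S_\mu(E)$ is at least $d(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $W$ be the exterior of the concordance. The rank of the map induced by $W$ is at least the stable rank of $\overline W\circ W$. By Theorem~\ref{thm:stable} and Lemma~\ref{lem:d}, this is at least the integer $\det K/|P|^2$, which is a multiple of the square-free part of $\det K$. If $K$ is quasi-alternating, then $\dim I^\natural(S^3,K)\le\det K$ by \cite{MO} and the spectral sequence of \cite{KM}. This gives the last statement.
\end{proof}

\section{Twisted knots and connected sums}\label{sec:twisted}

\begin{defn}
A knot $(E,\mu)$ in a homology sphere is \emph{positively twisted} if
\[
\dim S_{\lambda+\mu}(E)=\dim S_\lambda(E)+\dim V_\mu(E),
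\]
and \emph{negatively twisted} if
\[
\dim S_{\lambda-\mu}(E)=\dim S_\lambda(E)+\dim V_\mu(E).
\]
\end{defn}

Reversing the orientation of $E$ exchanges the two conditions. Each condition says that a triangle \eqref{eq:floer} is a short exact sequence, so the corresponding equality also holds for the stable ranks of any self-cobordism. Note also that $(E,\mu)$ is positively twisted if and only if $b_1\colon S_{\lambda+\mu}(E)\to V_\mu(E)$ is surjective.

For a knot $K\subset S^3$, write $E_K$ for its exterior and $\mu_k=\mu+k\lambda$, where $\mu$ is its usual meridian. Thus $(E_K,\mu_k)$ is the dual knot of $1/k$-surgery on $K$.

\begin{lem}\label{lem:dual}
For $K\subset S^3$ and $k\ge1$, the knot $(E_K,\mu_k)$ is positively twisted and the knot $(E_K,\mu_{-k})$ is negatively twisted.
\end{lem}

\begin{proof}
We have $\lambda+\mu_k=\mu_{k+1}$. By (I4), the first statement is the identity
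\[
(k+1)r_0+|1-(k+1)m_0|=\big(r_0+|m_0|\big)+\big(kr_0+|1-km_0|\big).
\]
It holds because the integers $-m_0$ and $1-km_0$ never have opposite signs. The second statement follows by taking mirrors.
\end{proof}

The proof of the next proposition is modeled on the gluing of sutured knot exteriors which underlies the additivity of $\tau$ in \cite{GLW}. We carry it out inside a genus one closure, so that it works over $\F$.

\begin{prop}\label{prop:sum}
A connected sum of positively twisted knots is positively twisted.
\end{prop}

\begin{proof}
Let $(E_1,\mu)$ and $(E_2,\mu)$ be positively twisted oriented knots, and let $(E,\mu)$ be their connected sum. Choose oriented curves $c_1,c_2$ in two different horizontal tori of $T^3$, whose projections to $R$ cross exactly once. We will choose the sign of the crossing below. Let $M$ be obtained by inserting $E_i$ along $c_i$, so that the oriented meridian $m_i$ of $c_i$ becomes $\mu$ and the surface framing becomes $\lambda+\mu$.

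Attach $0$-framed $2$-handles to $M$ along $m_1$ and $m_2$. By (I1), this cobordism induces the map $b_1\otimes b_1$, which is surjective.

Now slide $m_2$ over $m_1$ near the crossing, so that it becomes a $0$-framed crossing circle $\eta$. It bounds a disk in $T^3$ which meets $c_1$ and $c_2$ once each, with opposite signs. Attach the handle along $\eta$ first, and call the resulting $3$-manifold $M'$. Since the composite map is surjective, the remaining handle, attached to $M'$ along $m_1$, induces a surjection. It is therefore enough to show that
\[
M'=T^3[E;\lambda+\mu,\mu],
\]
with $m_1$ a copy of $\mu$ framed by $\partial E$.

Let $c$ be the oriented resolution of $c_1\cup c_2$. Its projection has no crossings, so it is isotopic to an essential curve in a horizontal torus. Surgery on $\eta$ in $T^3$ amounts to removing two small balls, one on each side of the disk, and identifying their boundaries. We may center these balls on the two new arcs of $c$. Then $c_1$ and $c_2$ are the two arcs of $c$ between the balls, each closed up by the identification.

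Take a tubular neighborhood $\nu c$ containing both balls. Its rotation about $c$ descends to the surgered neighborhood, and has fixed set $c_1\cup c_2$. So the exterior of $c_1\cup c_2$ in the surgered neighborhood is the product of a pair of pants with a circle. The fibers are meridians of $c_1$, $c_2$ and $c$. The union of this piece with $E_1$ and $E_2$ is $E$. Hence $M'$ is obtained from $T^3$ by inserting $E$ along $c$, and $m_1$ is a fiber, framed by the nearby fibers.

It remains to identify the surface framing of $c$. In the product piece, the sum of the framings of $c_1$ and $c_2$ is homologous to the band sum framing of $c$. So the band sum framing is the slope $\lambda+2\mu$ of $E$. The band of the resolution has a half twist. Therefore the band sum framing differs from the surface framing of $c$ by one full twist, whose sign is that of the crossing. (In a planar diagram, the two framings are the writhes before and after the resolution.) Thus the surface framing of $c$ is $\lambda+\mu$ for one sign of the crossing and $\lambda+3\mu$ for the other. We choose the first.
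\end{proof}

\section{Slice cables and cobordisms of exteriors}\label{sec:cables}

We now combine the two preceding sections.

\begin{prop}\label{prop:key}
Let $K\subset S^3$ and $k\ge2$. Suppose that $W\colon E_K\to E'$ is a $\Z/2$-homology cobordism and that $(E',\mu_k)$ is negatively twisted. Then the linking form of $\Sigma(K)$ is metabolic.
\end{prop}

\begin{proof}
Let $s_j$, $s_\lambda$ and $v_j$ be the stable ranks of $\overline W\circ W$, as in Lemma~\ref{lem:ineq}. They are also the stable ranks of the self-cobordism $W\circ\overline W$ of $E'$. Since $E_K(\mu_0)=S^3$ and $I^\sharp(S^3)=\F$, we have $v_0\le1$. The slope $\lambda-\mu_k$ is $\mu_{k-1}$, so the hypothesis on $E'$ gives
\begin{equation}\label{eq:neg}
s_{k-1}=s_\lambda+v_k.
\end{equation}
We claim that $s_1\le1$.

Suppose that $k=2$. By \eqref{eq:neg} and Lemma~\ref{lem:ineq}(1), $s_\lambda+v_2=s_1\le s_\lambda+v_0$. So $v_2\le1$, and Lemma~\ref{lem:ineq}(2) gives $2s_1\le v_0+v_2\le2$.

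Suppose that $k\ge3$. Then $(E_K,\mu_{k-2})$ is positively twisted by Lemma~\ref{lem:dual}, so $s_{k-1}=s_\lambda+v_{k-2}$. Adding \eqref{eq:neg}, we get
\[
2s_{k-1}=2s_\lambda+v_{k-2}+v_k.
\]
Lemma~\ref{lem:ineq}(2) now forces $s_\lambda=0$, and Lemma~\ref{lem:ineq}(1) gives $s_1\le v_0\le1$.

This proves the claim. Theorem~\ref{thm:stable}, applied to the meridian $\mu_1$, shows that $d(W)=1$. The proposition follows from Lemma~\ref{lem:d}.
\end{proof}

Call a knot $(E,\mu)$ \emph{$\Z/2$-slice} if $E(\lambda)$ bounds a $4$-manifold $Z$ for which the inclusion $\mu\subset Z$ is an isomorphism on $\F$-homology. If the knot bounds a disk in a $\Z/2$-homology ball, then the exterior of the disk is such a manifold. For odd $p$, the next lemma is essentially contained in \cite{CFHH}.

\begin{lem}\label{lem:cover}
Write $p=nr$, where $n$ is a power of $2$ and $r$ is odd. If $K_{p,1}$ is $\Z/2$-slice, then so is the connected sum of $n$ copies of $(E_K,\mu_p)$.
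\end{lem}

\begin{proof}
The Seifert fibration of the cable space extends over the $0$-surgery on $K_{p,1}$, away from $E_K$. Its fiber on $\partial E_K$ is the cabling slope $\mu+p\lambda=\mu_p$. When $K$ is the unknot, this $0$-surgery is $S^1\times S^2$, and $E_K$ is a neighborhood of a regular fiber $f$ of winding number $p$. So in general $S^3_0(K_{p,1})$ is obtained from $S^1\times S^2$ by replacing $\nu f$ with $E_K$. The meridian of $f$ becomes $\lambda$, and the fiber becomes $\mu_p$.

Let $Z$ be the given manifold bounded by $S^3_0(K_{p,1})$, and let $\tilde Z$ be its $n$-fold cyclic cover. Since $n$ is a power of $2$, the module $\F[\Z/n]$ has a filtration with trivial quotients. So the inclusion of the lifted meridian in $\tilde Z$ is again an isomorphism on $\F$-homology.

In the $n$-fold cover of $S^1\times S^2$, the curve $f$ lifts to $n$ regular fibers of winding number $r$. After an isotopy of the base, they lie in a fibered neighborhood of a single regular fiber $f'$. Replacing each of them by $E_K$ turns $\nu f'$ into the exterior $E$ of the connected sum of $n$ copies of $(E_K,\mu_p)$. The meridian of $f'$ becomes the longitude of $E$. Thus
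\[
\partial\tilde Z=E\cup Y,\qquad Y=(S^1\times S^2)\smallsetminus\nu f'.
\]

Since $r$ is odd, the inclusion $Y\subset S^1\times B^3$ is an isomorphism on $\F$-homology. So $Z'=\tilde Z\cup_Y(S^1\times B^3)$ has the $\F$-homology of a circle. Its boundary is $E(\lambda)$. By duality $H_1(Z',\partial Z';\F)=0$, so the meridian of $E$ generates $H_1(Z';\F)$.
\end{proof}

We can now prove Theorem~\ref{thm:cable}, in the following form.

\begin{thm}\label{thm:cablebody}
Let $K\subset S^3$ and $p\ge2$. If $K_{p,1}$ or $K_{p,-1}$ is $\Z/2$-slice, then the linking form of $\Sigma(K)$ is metabolic.
\end{thm}

\begin{proof}
After taking mirrors, we may assume that $K_{p,1}$ is $\Z/2$-slice. Let $n$ be as in Lemma~\ref{lem:cover}. Let $(E'',\mu'')$ be the connected sum of $n-1$ copies of $(E_K,\mu_p)$, or the unknot if $n=1$. It is positively twisted, by Lemma~\ref{lem:dual} and Proposition~\ref{prop:sum}.

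The $0$-surgery on a connected sum of two knots is the union of their exteriors, glued so that the meridians match. So Lemma~\ref{lem:cover} provides a $\Z/2$-homology cobordism $E_K\to-E''$ which identifies $\mu_p$ with $\mu''$. The knot $(-E'',\mu'')$ is negatively twisted. Apply Proposition~\ref{prop:key} with $k=p$.
\end{proof}

The same conclusion holds for the iterated cables of the shape considered in \cite{KP}.

\begin{cor}
Suppose that $\det K$ is not a square and that at most one of the integers $p_1,\dots,p_m\ge2$ is even. Then the iterated cable $K_{p_1,1;\dots;p_m,1}$ is not slice.
\end{cor}

\begin{proof}
Suppose that it is slice. If $p$ is odd and $L_{p,1}$ is $\Z/2$-slice, then so is $L$. This follows from Lemma~\ref{lem:cover} with $n=1$, since the condition does not depend on the choice of meridian. So we may remove odd cablings from the outside. Odd cablings do not change the determinant. We are left with a $\Z/2$-slice knot which is either $K$ itself or an even cable of a knot of determinant $\det K$. The second case contradicts Theorem~\ref{thm:cablebody}. The first contradicts Lemma~\ref{lem:d}, applied to a cobordism from $E_K$ to a solid torus, for which $d(W)=1$.
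\end{proof}

Finally, we turn to the concordance version of the Gordon--Luecke theorem.

\begin{proof}[Proof of Theorem~\ref{thm:GL}]
Let $W\colon E_K\to E_J$ be a $\Z/2$-homology cobordism. It preserves $\lambda$, so it identifies the meridian of $J$ with the slope $\mu_k$ of $K$ for some $k$. Suppose that $k\ne0$. After reversing all orientations if necessary, we have $k\ge1$. We show that the linking form of $\Sigma(K)$ is metabolic.

Suppose that $k\ge3$. The slope $\mu_{k-1}$ is the slope $-1$ of $J$, so $(E_J,\mu_{k-1})$ is negatively twisted by Lemma~\ref{lem:dual}. Proposition~\ref{prop:key} applies.

Suppose that $k$ is $1$ or $2$, and consider the stable ranks of $\overline W\circ W$. Both $E_K(\mu_0)$ and $E_J(\mu_k)$ are $S^3$, so $v_0\le1$ and $v_k\le1$. In either case $v_2\le3$, using Lemma~\ref{lem:ineq}(3) when $k=1$. By Theorem~\ref{thm:stable} and Lemma~\ref{lem:ineq}(2),
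\[
2d(W)\le2s_1\le v_0+v_2\le4.
\]
Since $d(W)$ is odd, it equals $1$. Lemma~\ref{lem:d} completes the proof.
\end{proof}

\begin{thebibliography}{DKMPS24}

\bibitem[ACMPS23]{ACMPS} P.~Aceto, N.~A. Castro, M.~Miller, J.~Park, and A.~Stipsicz, \emph{Slice obstructions from genus bounds in definite 4-manifolds}, arXiv:2303.10587.

\bibitem[AR26]{AR} I.~Agol and Q.~Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.

\bibitem[AS68]{AS} M.~F. Atiyah and G.~B. Segal, \emph{The index of elliptic operators. II}, Ann. of Math. \textbf{87} (1968).

\bibitem[Bha23]{Bha} D.~Bhat, \emph{Surgery exact triangles in instanton theory}, arXiv:2311.04242.

\bibitem[BD95]{BD} P.~J. Braam and S.~K. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[CFHH13]{CFHH} T.~D. Cochran, B.~D. Franklin, M.~Hedden, and P.~D. Horn, \emph{Knot concordance and homology cobordism}, Proc. Amer. Math. Soc. \textbf{141} (2013).

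\bibitem[DS19]{DS1} A.~Daemi and C.~Scaduto, \emph{Equivariant aspects of singular instanton Floer homology}, arXiv:1912.08982.

\bibitem[DS20]{DS2} A.~Daemi and C.~Scaduto, \emph{Chern--Simons functional, singular instantons, and the four-dimensional clasp number}, arXiv:2007.13160.

\bibitem[DKMPS24]{DKMPS} I.~Dai, S.~Kang, A.~Mallick, J.~Park, and M.~Stoffregen, \emph{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, Invent. Math. \textbf{238} (2024).

\bibitem[DW59]{DW} A.~Dold and H.~Whitney, \emph{Classification of oriented sphere bundles over a 4-complex}, Ann. of Math. \textbf{69} (1959).

\bibitem[Don87]{Don1} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).

\bibitem[Don02]{Don2} S.~K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

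\bibitem[GLW24]{GLW} S.~Ghosh, Z.~Li, and C.-M.~M. Wong, \emph{On the tau invariants in instanton and monopole Floer theories}, J. Topol. \textbf{17} (2024).

\bibitem[GME25]{GME} S.~Ghosh and M.~Miller Eismeier, \emph{Framed instanton homology and Fr{\o}yshov's $q_3$ invariant}, arXiv:2511.18885.

\bibitem[GL89]{GL} C.~McA. Gordon and J.~Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[HM24]{HM} K.~Hendricks and A.~Mallick, \emph{A note on cables and the involutive concordance invariants}, arXiv:2409.02192.

\bibitem[HKPS22]{HKPS} J.~Hom, S.~Kang, J.~Park, and M.~Stoffregen, \emph{Linear independence of rationally slice knots}, Geom. Topol. \textbf{26} (2022).

\bibitem[ISST25]{ISST} H.~Imori, T.~Sano, K.~Sato, and M.~Taniguchi, \emph{Cobordism maps in Khovanov homology and singular instanton homology II}, arXiv:2510.09399.

\bibitem[JZ23]{JZ} A.~Juh\'asz and I.~Zemke, \emph{Concordance surgery and the Ozsv\'ath--Szab\'o 4-manifold invariant}, J. Eur. Math. Soc. \textbf{25} (2023).

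\bibitem[KP22]{KP} S.~Kang and J.~Park, \emph{Torsion in the knot concordance group and cabling}, arXiv:2207.11870.

\bibitem[KPT25]{KPT} S.~Kang, J.~Park, and M.~Taniguchi, \emph{Smooth concordance of cables of the figure-eight knot}, preprint, 2025.

\bibitem[Kaw09]{Kaw} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. \textbf{25} (2009).

\bibitem[Kro05]{Kro} P.~B. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. \textbf{70} (2005).

\bibitem[KM11]{KM} P.~B. Kronheimer and T.~S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES \textbf{113} (2011).

\bibitem[KM19]{KM2} P.~B. Kronheimer and T.~S. Mrowka, \emph{Tait colorings, and an instanton homology for webs and foams}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[LY25]{LY} Z.~Li and F.~Ye, \emph{Instanton dimensions of knot surgeries over arbitrary fields}, arXiv:2511.17877.

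\bibitem[MO08]{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{On the Khovanov and knot Floer homologies of quasi-alternating links}, Proceedings of G\"okova Geometry-Topology Conference 2007, 2008.

\bibitem[Mei17]{Mei} J.~Meier, \emph{A note on cabled slice knots and reducible surgeries}, Michigan Math. J. \textbf{66} (2017).

\bibitem[Miy94]{Miy} K.~Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. \textbf{341} (1994).

\bibitem[RS05]{RS} D.~Ruberman and N.~Saveliev, \emph{Rohlin's invariant and gauge theory III. Homology 4-tori}, Geom. Topol. \textbf{9} (2005).

\bibitem[Sca15]{Sca} C.~Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. \textbf{8} (2015).

\bibitem[Ye25]{Ye} F.~Ye, \emph{Singular instanton homology of dual knots}, arXiv:2511.19883.

\bibitem[Zem19]{Zem} I.~Zemke, \emph{Knot Floer homology obstructs ribbon concordance}, Ann. of Math. \textbf{190} (2019).

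\end{thebibliography}
\end{document}
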